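\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\rs}{\widehat{\mathbb C}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title[Rational maps with infinite critical orbits]{A topological characterization of rational maps with infinite critical orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Thurston's characterization of rational maps for branched coverings whose critical points may have infinite, recurrent orbits in the Julia set. We assume that the map is expanding on its Julia set, and that every Julia point reaches a fixed scale infinitely often with bounded degree. These hypotheses hold for all Collet--Eckmann rational maps. Apart from Latt\`es examples, such a map is topologically conjugate to a rational map if and only if it has no \emph{foliated obstruction}: a continuous function of finite combinatorial energy whose level sets never cross under iteration. It follows that the topology of the Julia set alone often forces a map to be rational. By blowing up an arc of irrational slope, we show that these obstructions cannot be replaced by multicurves, even when no critical point is recurrent.
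\end{abstract}

\maketitle

\section{Introduction}

Let $F:S^2\to S^2$ be an orientation-preserving branched covering of degree $d\ge2$. Its \emph{postcritical set} $P(F)$ is the closure of the forward orbits of its critical values. When is $F$ a rational map in disguise?

If $P(F)$ is finite, Thurston's theorem \cite{DH} gives the answer. Outside the Euclidean cases, the only obstacle is a multicurve whose transition matrix has leading eigenvalue at least one. Combination theorems, such as those of Pilgrim and Tan Lei on blowing up an arc \cite{PT}, proceed by ruling out such multicurves. Thurston's theorem has been extended to maps whose infinite critical orbits converge to attracting or parabolic cycles \cite{CT1,ZJ,CT2}, and to certain maps with Siegel discs \cite{Z}.

Here we allow critical points that move about in the Julia set, possibly recurrently. We call a map \emph{conical} if pullbacks of small discs centered on its Julia set shrink, and if every Julia point lies in infinitely many such pullbacks of bounded degree. The rational maps in this class include the hyperbolic maps, the semihyperbolic maps and the Collet--Eckmann maps \cite{PRS}. The non-hyperbolic ones fill a set of positive measure in every degree \cite{A}.

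The rough idea is to replace the multicurve by a foliation with a transverse measure, given locally by the level sets of a continuous function $u$. Disjointness of the curves becomes the condition that the images of the leaves under any given iterate do not cross. The eigenvalue inequality becomes a bound on sums of squared oscillations of $u$. Both conditions are invariant under topological conjugacy. We call such a function a \emph{foliated obstruction}. Our first main result, Theorem A, may be stated as follows.

\begin{thm}
Let $F$ be a conical branched covering which is not conjugate to a Latt\`es map. Then $F$ is topologically conjugate to a rational map if and only if it has no foliated obstruction.
\end{thm}

For example, a conical map is conjugate to a rational map whenever every nondegenerate continuum in its Julia set contains a point accessible from the Fatou set. No hypothesis on the degree or on the combinatorics is needed.

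Our second result, Theorem B, shows that multicurves do not suffice. We construct a conical map with no recurrent critical point and with an infinite, totally disconnected postcritical set. All its multicurves have eigenvalue less than $1/30$, and yet it is not conjugate to a rational map.

The central idea in the proof of Theorem A is to follow Thurston's iteration by means of finitely many capacities, without using any Teichm\"uller space. If these capacities stay bounded, then $F$ is conjugate to a uniformly quasiregular map. If they do not, then some annulus becomes very thin. Its angular coordinates are equicontinuous, and any limit of them gives an obstruction.

The closest earlier results concern expanding maps for which \emph{all} pullbacks have bounded degree. For these, Ha\"\i ssinsky and Pilgrim \cite{HP,H} characterize rationality by quasisymmetric uniformization and by combinatorial modulus, building on Cannon \cite{C} and Bonk--Kleiner \cite{BK}. Those criteria exclude recurrent critical points, and they do not produce an obstruction when they fail.

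Several ingredients below are borrowed. The principle that wide families of curves cannot cross comes from Kahn's near-degenerate regime \cite{K}; see also \cite{CFP}, and \cite{DL} for its use in realization problems. Applying the Heinonen--Koskela theorem at scales of bounded degree is due to Przytycki and Rohde \cite{PR}. Magnifying a line field at a conical point is a standard technique \cite{Mc,MM}. Sums of squared oscillations are related to Sobolev regularity in \cite{Ma}. Postcritically finite blow-ups of pillowcase maps are studied in \cite{BHI}.

\medskip\noindent{\bf Organization of the paper.}
\begin{itemize}
\item \S\ref{s:defs} contains the definitions, the precise statements and two conformal estimates.
\item \S\ref{s:A} proves Theorem A.
\item \S\ref{s:B} proves Theorem B.
\item \S\ref{s:comp} proves the corollaries and notes what remains open.
\end{itemize}

\medskip\noindent{\bf Example: a diagonal map of the pillowcase.}
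Let $F(x,y)=(mx,ny)$ on the quotient of $\R^2/\Z^2$ by $\pm1$, where $m,n\ge2$. A horizontal curve has $n$ preimages, each of degree $m$, so its eigenvalue is $n/m$. Take $u=y$. A $k$th pullback of a small disc has area comparable to $(mn)^{-k}$, and the squared oscillation of $u$ on it is comparable to $n^{-2k}$. Sums of squared oscillations over disjoint pullbacks are therefore bounded exactly when $n/m\ge1$.

\section{Conical maps and foliated obstructions}\label{s:defs}

\subsection{Conical branched coverings}
We identify $S^2$ with $\rs$. Spherical discs are written $B(y,r)$ and Euclidean discs $\D(z,\rho)$. Let $U_n(x,r)$ be the component of $F^{-n}(B(F^n(x),r))$ containing $x$.

Let $\Omega_0\neq\rs$ be an open set, possibly empty, such that $F(\overline{\Omega_0})\subset\Omega_0$ and $F$ is holomorphic on $\Omega_0$. Put
\[ \Omega=\bigcup_{n\ge0}F^{-n}(\Omega_0),\qquad J=\rs-\Omega . \]
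Both sets are completely invariant, and $J$ is compact and nonempty.

\begin{defn}
The map $F$ is \emph{conical}, with \emph{Fatou set} $\Omega$ and \emph{Julia set} $J$, if there are $r>0$ and $D\ge1$ such that:
\begin{itemize}
\item[(C1)] $\sup_{x\in J}\diam U_n(x,r)\to0$ as $n\to\infty$;
\item[(C2)] for every $x\in J$ there are infinitely many $n$ for which $F^n$ has degree at most $D$ on $U_n(x,r)$.
\end{itemize}
The integers in (C2) are the \emph{good times} of $x$. A topological conjugate of a conical map is also called conical.
\end{defn}

No lower bound on the frequency of good times is assumed. Conditions (C1) and (C2) persist when $r$ is decreased. Hence they persist under topological conjugacy, with a new $r$.

By (C1), we may decrease $r$ so that none of the sets $U_n(x,r)$, with $x\in J$ and $n\ge0$, contains two critical values of $F$. A simply connected domain containing at most one critical value has simply connected preimage components. By induction, $U_n(x,s)$ is then simply connected for all $x\in J$, $n\ge0$ and $s\le r$. We fix such a small $r$.

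\subsection{Collars and their lifts}
A \emph{collar} is a pair $(K,V)$, where $V$ is a simply connected domain which is not dense in the sphere, and $K\subset V$ is a continuum with nonempty interior and connected complement. Thus $V-K$ is an annulus.

A \emph{lift of level $n$} of $(K,V)$ is a pair $(K',V')$, where $V'$ is a simply connected component of $F^{-n}(V)$ and $K'\subset V'$ is a component of $F^{-n}(K)$. It is again a collar, by the maximum principle. Its \emph{degree} is the degree of $F^n|V'$.

Choose finitely many points $y_i\in J$ such that the discs $B(y_i,r/8)$ cover $J$, and put
\[ K_i=\overline{B(y_i,r/4)},\qquad V_i=B(y_i,r/2). \]
Let $n$ be a good time of $x\in J$, and choose $i$ with $F^n(x)\in B(y_i,r/8)$. Then $(K_i,V_i)$ has a lift of level $n$ and degree at most $D$ such that
\begin{equation}\label{e:standard}
U_n(x,r/8)\subset K'\subset V'\subset U_n(x,5r/8).
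\end{equation}
We call this lift a \emph{standard collar at $x$}. Every point of $J$ has arbitrarily small standard collars.

\subsection{Foliated obstructions}
Write $\osc_K u=\max_K u-\min_K u$.

\begin{defn}
A \emph{foliated obstruction} for $F$ is a nonconstant continuous function $u:\Delta\to\R$, defined on an open topological disc $\Delta\subset S^2$, with the following properties.
\begin{itemize}
\item[(O1)] $u$ is locally constant on $\Delta\cap\Omega$.
\item[(O2)] \emph{Finite energy.} For every collar $(K,V)$ and every $D'$, there is a constant $C$ such that
\[ \sum_j(\osc_{K'_j}u)^2\le C \]
whenever the $(K'_j,V'_j)$ are lifts of $(K,V)$, of any levels and of degree at most $D'$, and the $V'_j$ are disjoint subsets of $\Delta$.
\item[(O3)] \emph{No crossing.} Let $\phi_1,\phi_2:B\to\Delta$ be continuous inverse branches of the same iterate $F^n$, defined on an open disc $B$. Then the image under
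\[ \Phi=(u\circ\phi_1,\,u\circ\phi_2):B\to\R^2 \]
of any loop in $B$ has winding number zero about every point not on it.
\end{itemize}
\end{defn}

The definition involves no metric, so obstructions are carried to obstructions by topological conjugacies.

\subsection{Statement of main results}

\begin{thmA}[Characterization of conical rational maps]
Let $F$ be a conical branched covering of degree at least two.
\begin{enumerate}
\item If $F$ has no foliated obstruction, then $F$ is topologically conjugate to a rational map.
\item If $F$ has a foliated obstruction and is topologically conjugate to a rational map $f$, then $f$ is a Latt\`es map with orbifold $(2,2,2,2)$.
\end{enumerate}
\end{thmA}

Call a point of $J$ \emph{accessible} if it is the endpoint of a path which otherwise lies in $\Omega$.

\begin{cor}\label{c:access}
Let $F$ be conical. If $F$ is not conjugate to a rational map, then $J$ contains uncountably many disjoint nondegenerate continua, none of which contains an accessible point.
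\end{cor}

In particular, a conical map whose Julia set is a Cantor set, a dendrite or a Sierpi\'nski gasket is conjugate to a rational map.

\begin{cor}\label{c:mating}
Let $p_1,p_2$ be polynomials of the same degree with connected, locally connected Julia sets. Suppose that nearby points of the filled Julia set $K(p_1)$ are joined in $K(p_1)$ by small arcs which meet $J(p_1)$ in countable sets. Suppose also that the topological mating of $p_1$ and $p_2$ is a conical map of a sphere, whose Fatou set is the image of the interiors of $K(p_1)$ and $K(p_2)$. Then the mating is conjugate to a rational map.
\end{cor}

The hypothesis on $p_1$ holds for the basilica, the rabbit and the other starlike polynomials of \cite{PT}.

A \emph{multicurve} $\Gamma$ is a finite set of disjoint, pairwise nonisotopic simple closed curves in $S^2-P(F)$, each having at least two points of $P(F)$ on either side. The $(\gamma',\gamma)$ entry of its transition matrix is $\sum1/\deg(F|\beta)$, summed over the components $\beta$ of $F^{-1}(\gamma)$ isotopic to $\gamma'$ in $S^2-P(F)$. Let $\lambda(\Gamma)$ be the leading eigenvalue. For rational maps $\lambda(\Gamma)\le1$, whether or not $P(F)$ is finite \cite[Appendix B]{Mc}.

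\begin{thmB}[Blowing up an irrational arc]
There is a branched covering $F$ of the sphere such that:
\begin{enumerate}
\item $F$ is conical, $J=S^2$, and every time is a good time, with $D=2$;
\item $P(F)$ is infinite and totally disconnected, and contains no critical point;
\item $\lambda(\Gamma)<1/30$ for every multicurve $\Gamma$;
\item $F$ is not topologically conjugate to a rational map.
\end{enumerate}
\end{thmB}

\subsection{Two conformal estimates}
On a Riemann surface, let $\mathcal E(u;A)=\int_A|\nabla u|^2$ be the Dirichlet energy. The modulus of a flat cylinder is its height divided by its circumference. The \emph{capacity} $\capa(K,V)$ of a collar is the reciprocal of the modulus of $V-K$. It equals the least energy of a function which is $1$ on $K$ and tends to $0$ at $\partial V$. It also equals the modulus of the family of paths joining $K$ to $\partial V$.

\begin{lemma}[Capacity and oscillation]\label{l:cap}
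Let $(K,V)$ and $(K',V')$ be collars.
\begin{enumerate}
\item If $g:V'\to V$ is a proper holomorphic map of degree at most $D'$ with $g(K')\subset K$, then $\capa(K',V')\le D'\capa(K,V)$.
\item If $u$ is harmonic on $V$, then $(\osc_Ku)^2\le\capa(K,V)\,\mathcal E(u;V-K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), compose the extremal function of $(K,V)$ with $g$.

For (2), represent $V-K$ as a flat cylinder of circumference one. By the maximum principle, $u$ oscillates by at least $\osc_Ku$ on each horizontal circle. By Cauchy--Schwarz, the integral of $|\nabla u|^2$ over that circle is at least $(\osc_Ku)^2$. Now integrate over the height.
\end{proof}

\begin{lemma}[Good pullbacks are round]\label{l:round}
Let $\mathcal H$ be a compact set of homeomorphisms of $\rs$, and let $0<s<s'<r$. There is a constant $C$ with the following property. Let $n$ be a good time of $x\in J$, and let $h,\tilde h\in\mathcal H$. Suppose that $\tilde h\circ F^n\circ h^{-1}$ is holomorphic and that $h(U_n(x,r))\subset\C$. Then for some $\rho>0$,
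\[ \D(h(x),\rho)\subset h(U_n(x,s))\subset h(U_n(x,s'))\subset\D(h(x),C\rho). \]
\end{lemma}

\begin{proof}
Put $y=F^n(x)$ and $U=h(U_n(x,r))$. By compactness of $\mathcal H$, the set $\tilde h(B(y,s))$ contains a ball of definite radius $\epsilon$ about $\tilde h(y)$ in the hyperbolic metric of $\tilde h(B(y,r))$. By the Schwarz lemma, $h(U_n(x,s))$ contains the hyperbolic $\epsilon$-ball about $h(x)$ in $U$.

The image under $\tilde h$ of the collar $(\overline{B(y,s')},B(y,r))$ has bounded capacity, again by compactness. By Lemma \ref{l:cap}(1), the set $h(U_n(x,s'))$ lies in a continuum of bounded capacity in $U$. Hence it has bounded hyperbolic diameter in $U$. Since $U$ is simply connected, the Koebe distortion theorem gives the conclusion.
\end{proof}

\section{Proof of Theorem A}\label{s:A}

In \S3.1 we define a sequence of capacities $W_n$. In \S3.2 and \S3.3 we treat the cases where it is unbounded and bounded; together they give part (1). Part (2) is proved in \S3.4.

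\subsection{The pulled-back structures}
Let $X_n$ be the sphere with the complex structure for which $F^n:X_n\to\rs$ is holomorphic. Then $F^k:X_n\to X_{n-k}$ is holomorphic for $k\le n$. On $F^{-k}(\Omega_0)$, the structures $X_n$ with $n\ge k$ all agree. Write $\capa_n$ and $\mathcal E_n$ for capacity and energy in $X_n$, and put
\[ W_n=\max_{m\le n}\ \max_i\ \capa_m(K_i,V_i). \]
This is a positive nondecreasing sequence. By Lemma \ref{l:cap}(1), every standard collar of level at most $n$ satisfies
\begin{equation}\label{e:cap}
\capa_n(K',V')\le D\,W_n .
\end{equation}

\begin{lemma}[One scale controls all scales]\label{l:scales}
For each $\delta>0$ there is a constant $C(\delta)$ such that, for all $n$, the family of paths of spherical diameter at least $\delta$ has modulus at most $C(\delta)W_n$ in $X_n$. In particular, for every collar $(K,V)$ there is a constant $C$ with $\capa_m(K,V)\le CW_n$ whenever $m\le n$.
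\end{lemma}

\begin{proof}
Each point $x$ lies in the interior of $K'$ for some collar $(K',V')$ with $\diam V'<\delta$ and $\sup_n\capa_n(K',V')/W_n<\infty$. For $x\in J$, take a standard collar and use \eqref{e:cap}. For $x\in\Omega$, take a small collar on which the structures $X_n$ eventually agree.

Finitely many of these sets $K'$ cover the sphere. A path of diameter at least $\delta$ starts in one of them and must leave the corresponding $V'$. The first assertion follows by subadditivity of modulus. For the second, take $\delta$ to be the distance from $K$ to $\partial V$.
\end{proof}

\subsection{Unbounded capacities}

\begin{prop}[Degeneration gives an obstruction]\label{p:unbounded}
If $W_n\to\infty$, then $F$ has a foliated obstruction.
\end{prop}

\begin{proof}
There are an index $i$ and infinitely many $n$ with $\capa_n(K_i,V_i)=W_n$. We consider only these $n$. Let $A=V_i-K_i$. In $X_n$ this annulus is conformally a flat cylinder of circumference one and height $1/W_n$. Let $\theta_n:A\to\R/\Z$ be its angular coordinate. Then $\theta_n$ is harmonic in $X_n$, it has degree one on a core curve of $A$, and
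\begin{equation}\label{e:energy}
\mathcal E_n(\theta_n;A)=1/W_n .
\end{equation}

\smallskip\noindent{\bf Step 1: the $\theta_n$ are equicontinuous.}
Let $x\in A\cap J$ and $N\ge1$. Choose standard collars $(K^1,V^1),\dots,(K^N,V^N)$ at $x$ with $V^1\subset A$ and $V^{j+1}\subset K^j$. Lift $\theta_n$ to a real function on $V^1$. For large $n$, Lemma \ref{l:cap}(2) and \eqref{e:cap} give
\[ (\osc_{K^N}\theta_n)^2\le(\osc_{K^j}\theta_n)^2\le DW_n\,\mathcal E_n(\theta_n;V^j-K^j) \]
for each $j$. The annuli $V^j-K^j$ are disjoint. Summing over $j$ and using \eqref{e:energy}, we get $(\osc_{K^N}\theta_n)^2\le D/N$. Since $K^N$ is a neighborhood of $x$, the family is equicontinuous at $x$.

Now let $x\in A\cap\Omega$. A small collar around $x$ has capacity independent of $n$ for large $n$. By Lemma \ref{l:cap}(2) and \eqref{e:energy}, the oscillation of $\theta_n$ on a fixed neighborhood of $x$ tends to zero.

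After passing to a subsequence, $\theta_n$ therefore converges locally uniformly to a map $\theta:A\to\R/\Z$ which is locally constant on $A\cap\Omega$. It has degree one on a core curve, so it is not constant. Choose a disc $\Delta\subset A$ on which $\theta$ is not constant, and choose real lifts $u_n\to u$ of $\theta_n\to\theta$ on $\Delta$. Then $u$ satisfies (O1).

\smallskip\noindent{\bf Step 2: $u$ has finite energy.}
Consider finitely many lifts $(K'_j,V'_j)$ of a collar $(K,V)$, as in (O2). Once $n$ exceeds their levels, Lemmas \ref{l:cap}(1) and \ref{l:scales} give $\capa_n(K'_j,V'_j)\le D'CW_n$, where $C$ depends only on $(K,V)$. Hence
\[ \sum_j(\osc_{K'_j}u_n)^2\le D'CW_n\sum_j\mathcal E_n(u_n;V'_j)\le D'C . \]
Letting $n\to\infty$ proves (O2).

\smallskip\noindent{\bf Step 3: there is no crossing.}
Let $\phi_1,\phi_2:B\to\Delta$ be inverse branches of $F^k$. For $n\ge k$ they are conformal embeddings of $B\subset X_{n-k}$ into $X_n$. So both components of $\Phi_n=(u_n\circ\phi_1,u_n\circ\phi_2)$ have energy at most $1/W_n$ in the same structure $X_{n-k}$. By Cauchy--Schwarz,
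\[ \operatorname{area}\Phi_n(B)\le\int_B|d(u_n\circ\phi_1)\wedge d(u_n\circ\phi_2)|\le1/W_n\to0 . \]
Suppose that the image under $\Phi=\lim\Phi_n$ of a loop $\gamma\subset B$ has nonzero winding number about some point. Then for large $n$, the loop $\Phi_n\circ\gamma$ has nonzero winding number about every point of a fixed small disc. Since $\gamma$ is contractible in $B$, this disc lies in $\Phi_n(B)$. This contradicts the area bound, so (O3) holds.
\end{proof}

\subsection{Bounded capacities}
We use two known theorems.

The first is due to Heinonen and Koskela \cite{HK}. Let $H$ be an orientation-preserving homeomorphism of $\C$ such that, at every $z\in\C$,
\begin{equation}\label{e:HK}
\liminf_{\rho\to0}\ \frac{\max_{|w-z|=\rho}|H(w)-H(z)|}{\min_{|w-z|=\rho}|H(w)-H(z)|}\le C .
\end{equation}
Then $H$ is quasiconformal, with dilatation bounded in terms of $C$.

The second is due to Sullivan \cite{S}; see also \cite{BF}. If all iterates of a quasiregular map of $\rs$ have uniformly bounded dilatation, then the map is quasiconformally conjugate to a rational map.

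\begin{prop}[Bounded geometry gives a rational map]\label{p:bounded}
If $W_n$ is bounded, then $F$ is topologically conjugate to a rational map.
\end{prop}

\begin{proof}
Let $h_n:X_n\to\rs$ be the conformal isomorphism fixing $0$, $1$ and $\infty$.

\smallskip\noindent{\bf Step 1: the $h_n$ and their inverses are equicontinuous.}
Every point $x$ has a neighborhood which is separated from two of the points $0,1,\infty$ by an annulus whose modulus in $X_n$, for all large $n$, is as large as we please. For $x\in\Omega$ this holds because the structures eventually agree near $x$. For $x\in J$ it follows from \eqref{e:cap} and Gr\"otzsch's inequality, applied to many nested standard collars. The image of this neighborhood under $h_n$ is small. So the $h_n$ are equicontinuous.

Suppose that along some subsequence $n\to\infty$ there are points $x_n,x'_n$ a definite distance apart, with the distance $\epsilon_n$ from $h_n(x_n)$ to $h_n(x'_n)$ tending to zero. Consider the circles about $h_n(x_n)$ with radii between $2\epsilon_n$ and a small constant. The modulus of this family tends to infinity. The preimage under $h_n$ of each circle separates $x_n$ and $x'_n$ from two of $0,1,\infty$, so its diameter is bounded below. This contradicts Lemma \ref{l:scales}. So the inverses are equicontinuous too.

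Let $\mathcal H$ be the set of subsequential limits of $(h_n)$. It is a compact set of orientation-preserving homeomorphisms fixing $\infty$. The maps $h_{n-k}\circ F^k\circ h_n^{-1}$ are rational. Taking limits, for every $h\in\mathcal H$ and $k\ge0$ we obtain $h^{(k)}\in\mathcal H$ such that
\begin{equation}\label{e:rational}
h^{(k)}\circ F^k\circ h^{-1}\quad\text{is rational.}
\end{equation}

\smallskip\noindent{\bf Step 2: the maps $\hat h\circ h^{-1}$, for $h,\hat h\in\mathcal H$, are uniformly quasiconformal.}
We verify \eqref{e:HK} for $H=\hat h\circ h^{-1}$ at $z=h(x)\neq\infty$. If $x\in\Omega$, then near $x$ both $h$ and $\hat h$ are conformal for the eventual common structure. So $H$ is conformal near $z$.

Suppose $x\in J$. By compactness, there is $s<r/2$ such that the image of any annulus $B(y,r/2)-\overline{B(y,s)}$ under any element of $\mathcal H$ has modulus greater than $D$. Let $k$ be a large good time of $x$. By \eqref{e:rational} and Lemma \ref{l:cap}(1), the set
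\[ h\bigl(U_k(x,r/2)-U_k(x,s)\bigr) \]
contains an annulus of modulus greater than one surrounding $z$. By Teichm\"uller's modulus theorem, it contains a round circle centered at $z$. Now apply Lemma \ref{l:round}, \emph{Good pullbacks are round}, to $\hat h$ and $\hat h^{(k)}$. It shows that $H$ maps this circle into a ring $\{\rho\le|w-H(z)|\le C\rho\}$, where $C$ is independent of $x$, $k$, $h$ and $\hat h$. By (C1), the radii of these circles tend to zero as $k\to\infty$. This proves \eqref{e:HK}.

\smallskip\noindent{\bf Step 3: conclusion.}
Fix $h\in\mathcal H$. For every $k$,
\[ (h\circ F\circ h^{-1})^k=\bigl(h\circ(h^{(k)})^{-1}\bigr)\circ\bigl(h^{(k)}\circ F^k\circ h^{-1}\bigr). \]
The first factor is uniformly quasiconformal and the second is rational. Sullivan's theorem completes the proof.
\end{proof}

Propositions \ref{p:unbounded} and \ref{p:bounded} prove part (1) of Theorem A.

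\subsection{Obstructed rational maps are Latt\`es maps}
We now prove part (2). After conjugating, we may assume that $F=f$ is rational and satisfies (C1) and (C2) on the completely invariant set $J$. By (C1), the iterates are not equicontinuous at any point of $J$. So $J$ is contained in the usual Julia set $J(f)$.

Let $u$ be a foliated obstruction. Shrinking $\Delta$, we may assume that it is a bounded subset of $\C$.

\smallskip\noindent{\bf Step 1: $u$ belongs to the Sobolev space $W^{1,3/2}_{\rm loc}(\Delta)$.}
Let $S\subset\Delta$ be a closed square and let $\epsilon>0$ be small. Apply \eqref{e:standard} and Lemma \ref{l:round} with $\mathcal H=\{\mathrm{id}\}$. Each $x\in J\cap S$ has a standard collar with
\[ \D(x,\rho)\subset K'\subset V'\subset\D(x,C\rho)\subset\Delta,\qquad\rho<\epsilon, \]
where $C$ is uniform. By the Besicovitch covering theorem, countably many of the inner discs $B_j=\D(x_j,\rho_j)$ cover $J\cap S$ with multiplicity at most an absolute constant $N$. Put
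\[ o_j=\osc_{K'_j}u,\qquad \psi_\epsilon=\sup_j\ (o_j/\rho_j)\,1_{B_j}. \]

Given $t>0$, apply the Vitali covering lemma to the discs $\D(x_j,C\rho_j)$ for which $o_j>t\rho_j$. It yields a disjoint subfamily whose five-fold enlargements cover $\{\psi_\epsilon>t\}$. The corresponding sets $V'_j$ are disjoint. Summing over this subfamily, and applying (O2) to the finitely many collars $(K_i,V_i)$, we get
\[ \operatorname{area}\{\psi_\epsilon>t\}\le25\pi C^2\sum\rho_j^2\le25\pi C^2t^{-2}\sum o_j^2\le C't^{-2}, \]
with $C'$ independent of $\epsilon$. So the $\psi_\epsilon$ are bounded in $L^{3/2}(\Delta)$. Let $\psi$ be a weak limit along a sequence $\epsilon\to0$.

Let $I\subset S$ be a segment. The set $u(I)$ is an interval, and $u(I\cap\Omega)$ is countable by (O1). Hence $\osc_Iu$ is at most the sum of the $o_j$ for which $B_j$ meets $I$. Integrate over the horizontal segments of a rectangle $R=[\xi_0,\xi_1]\times[\eta_0,\eta_1]\subset S$. Writing $R_{2\epsilon}$ for the $2\epsilon$-neighborhood of $R$, we get
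\[ \int_{\eta_0}^{\eta_1}|u(\xi_1,\eta)-u(\xi_0,\eta)|\,d\eta\le\sum_{B_j\cap R\neq\emptyset}2\rho_jo_j\le N\int_{R_{2\epsilon}}\psi_\epsilon . \]
In the limit, the left side is at most $N\int_R\psi$. Since $R$ is arbitrary, the horizontal difference quotients of $u$ are bounded almost everywhere by $N$ times the corresponding horizontal averages of $\psi$. So they are bounded in $L^{3/2}$. The same holds vertically, which proves the claim.

Let $E$ be the set of Lebesgue points of $\nabla u$ at which $\nabla u\neq0$. It has positive area, since $u$ is not constant, and it lies in $J$ by (O1). For $x\in E$, let $\ell(x)$ be the kernel of $du(x)$.

\smallskip\noindent{\bf Step 2: the lines $\ell(x)$ have consistent images.}
Suppose that $x_1,x_2\in E$ are not critical for $f^n$, and that $f^n(x_1)=f^n(x_2)=y$. We claim that $Df^n$ sends $\ell(x_1)$ and $\ell(x_2)$ to the same line.

Let $\phi_1,\phi_2$ be the inverse branches sending $y$ to $x_1,x_2$, and let $\Phi$ be as in (O3). Then $y$ is a Lebesgue point of $D\Phi$. In a local coordinate, the derivatives of the maps $z\mapsto\Phi(y+tz)/t$ converge to $D\Phi(y)$ in $L^1(\D)$ as $t\to0$. By Fubini's theorem, for small $t$ there is a circle of radius between $1/2$ and $1$ on which this map is uniformly close to the linear map $D\Phi(y)$ plus a constant. If $D\Phi(y)$ were invertible, the image of the circle would have winding number $\pm1$ about some point, contrary to (O3). So $D\Phi(y)$ is singular, which is the claim.

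\smallskip\noindent{\bf Step 3: magnification.}
Fix $x\in E$, and rotate so that $\ell(x)$ is horizontal. Let $n_j\to\infty$ be good times of $x$, and let $\chi_j:(\D,0)\to(U_{n_j}(x,r),x)$ be Riemann maps. After the target disc is identified with $\D$, each map $f^{n_j}\circ\chi_j$ is a Blaschke product of degree at most $D$ fixing $0$. Limits of such products are nonconstant. Put $t_j=|\chi'_j(0)|/4$, so that $t_j\to0$. By Koebe's theorems, a subsequence of the maps
\[ g_j(z)=f^{n_j}(x+t_jz),\qquad z\in\D, \]
converges locally uniformly to a nonconstant holomorphic map $g$.

For any $\epsilon>0$, consider the set of $z\in\D$ such that $x+t_jz\in E$ and $\ell(x+t_jz)$ is within $\epsilon$ of horizontal. Because $x$ is a Lebesgue point, the area of this set tends to that of $\D$. Since $J$ is closed and invariant, it follows that $g(\D)\subset J$. So $J(f)$ has interior, and therefore $J(f)=\rs$. Consequently
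\[ G_m=f^m\circ g:\D\to\rs \]
is surjective for all $m$ greater than some $m_0$.

Suppose $G_m(z_1)=G_m(z_2)$, where neither point is critical. Let $T$ be the local map with $T(z_1)=z_2$ and $G_m\circ T=G_m$. It is the limit of the corresponding maps $T_j$ for $f^m\circ g_j$. In any small neighborhood of $z_1$, and for large $j$, we can find $z$ such that both $z$ and $T_j(z)$ lie in the set just considered. By Step 2, the argument of $T'_j(z)$ is within $2\epsilon$ of $\pi\Z$. Hence $T'(z_1)$ is real. The same holds at all nearby points, so \emph{every such $T$ is affine with real derivative}.

\smallskip\noindent{\bf Step 4: the orbifold.}
Let $m>m_0$. At a critical point of $G_m$ of local degree $\nu$, there is a local deck transformation with derivative $e^{2\pi i/\nu}$. This number is real by Step 3, so $\nu=2$.

Choose a coordinate $w$ on the target for which $\infty$ is not a critical value of $G_m$. If $\zeta$ is a local inverse of $G_m$, then $\zeta''/\zeta'$ does not depend on the choice of branch, because the transitions are affine. This function is holomorphic at every finite point which has a noncritical preimage. At a critical value, some branch $\zeta$ behaves like a square root, so there is a simple pole with residue $-1/2$. In particular, all preimages of a critical value are critical. At infinity, $\zeta''/\zeta'=-2/w+O(w^{-2})$. By the residue theorem, the set $P_m$ of critical values of $G_m$ has exactly four points.

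Let $\nu_m$ equal $2$ on $P_m$ and $1$ elsewhere. Since $G_{m+k}=f^k\circ G_m$ and $G_m$ is onto,
\begin{equation}\label{e:orb}
\nu_{m+k}(f^k(w))=\nu_m(w)\deg_wf^k\qquad\text{for all }w\in\rs .
\end{equation}
Take $k=3$. By \eqref{e:orb}, every critical value of $f^3$ lies in $P_{m+3}$. Conversely, a point of $P_{m+3}$ which was not a critical value of $f^3$ would have $d^3\ge8$ preimages in $P_m$, which is impossible. So $P_{m+3}$ is the set of critical values of $f^3$, and $\nu_m$ is independent of $m$ for large $m$. Now \eqref{e:orb} with $k=1$ says that $f$ is a self-covering of an orbifold of signature $(2,2,2,2)$. Thus $f$ is a Latt\`es map \cite[\S9]{DH}. This completes the proof of Theorem A. \qed

\section{Proof of Theorem B}\label{s:B}

We blow up an affine map of the pillowcase along a segment parallel to its less expanded eigendirection. The foliation in that direction survives the surgery, and it has no closed leaves.

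\subsection{The arc}
Let $\mathcal G$ be the group of maps $z\mapsto\pm z+m$ of $\R^2$, where $m\in\Z^2$. Let $Q=\R^2/\mathcal G$ with its flat metric. This is a sphere with four \emph{corners}. The symmetric matrix
\[ A=1000\begin{pmatrix}5&2\\2&1\end{pmatrix} \]
has eigenvalues $a=1000(3+2\sqrt2)$ and $b=1000(3-2\sqrt2)$, and
\begin{equation}\label{e:numbers}
b>170,\qquad (ab+1)/a^2<1/30 .
\end{equation}
It induces a branched covering $L:Q\to Q$ of degree $ab$. The critical points of $L$ are simple, and its critical values are the corners. The corners are mapped to corners and are not critical.

Call the eigendirection of $b$ \emph{weak}; it has slope $-(1+\sqrt2)$. Let $\tau$ be a unit linear form vanishing on it, so that $\tau\circ A=a\tau$.

Let $N\subset Q$ be the image of the open $1/100$-neighborhood of the grid $(\frac12\Z\times\R)\cup(\R\times\frac12\Z)$. Let $\Lambda$ be the compact set of points whose $L$-orbits never meet $N$. It is totally disconnected, since under iteration of $A$ any nondegenerate continuum eventually meets the grid.

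A weak segment of length $1$ meets at most three of the strips defining $N$, each in length less than $0.06$. So the image of any weak segment of length $1/100$ contains two disjoint closed segments of length $1/100$ which avoid $N$. By nesting, every weak segment of length $1/100$ contains uncountably many points of $L^{-1}(\Lambda)$.

Apply this to a segment in $N$. We obtain a weak segment $\alpha\subset N$ such that $\sigma=L(\alpha)$ has length less than $1/100$, and the endpoints $v_1,v_2$ of $\sigma$ lie in $\Lambda$ and have infinite orbits. The closed disc of radius $|\sigma|$ about $v_1$ is an embedded Euclidean disc. In particular, $\alpha$ contains no corner and no critical point.

Let $P$ be the union of the corners and the closures of the orbits of $v_1$ and $v_2$. Then $P$ is infinite, compact and totally disconnected, and $L(P)\subset P$. Moreover, $P$ is disjoint from $\alpha$ and from the critical points of $L$.

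\subsection{The blown-up map}
Following \cite{PT}, cut $Q$ open along $\alpha$ and glue in a closed disc $Z$, which is a copy of $Q$ cut open along $\sigma$. This gives a sphere $Y$ and a branched covering $G:Y\to Q$, equal to $L$ outside $Z$ and to the natural map on $Z$. It has degree $ab+1$. Its critical points are those of $L$ and the two endpoints of $\alpha$, and all are simple. Give $Y$ the length metric pulled back by $G$.

Define a collapsing map $c:Y\to Q$ as follows. Outside $Z$ it is the identity. For $y\in Z$, let $c(y)$ be the point of $\alpha$ whose image in $\sigma$ lies at distance
\[ \min\{\operatorname{dist}(G(y),v_1),\,|\sigma|\} \]
from $v_1$. The map $c$ is $(1/b)$-Lipschitz. Each of its fibers is a point, an arc or a closed disc, so it is \emph{monotone}: it is onto and has connected fibers.

To obtain an expanding model we pass to the space of orbits, as in \cite{IS}. For $1\le n\le\infty$ put
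\[ \Sigma_n=\{(y_j)_{0\le j<n}\ :\ y_j\in Y,\ G(y_j)=c(y_{j+1})\}, \]
and let $p_n:\Sigma_n\to Q$ send a sequence to $c(y_0)$. Write $\Sigma=\Sigma_\infty$ and $p=p_\infty$. Let $\pi:\Sigma\to Y$ be the first coordinate and $F:\Sigma\to\Sigma$ the shift. Then $p=c\circ\pi$ and $p\circ F=G\circ\pi$. Consequently, for every $x\in\Sigma$,
\begin{equation}\label{e:either}
p(x)\in\alpha\qquad\text{or}\qquad p(F(x))=L(p(x)).
\end{equation}

\begin{lemma}[The model is a conical map of a sphere]
The space $\Sigma$ is a sphere, and $F$ is a branched covering of degree $ab+1$ satisfying parts (1) and (2) of Theorem B.
\end{lemma}

\begin{proof}
We use two classical facts. A monotone map between two-spheres is a uniform limit of homeomorphisms \cite{Y}, and so has degree $\pm1$. An inverse limit of spheres under uniform limits of homeomorphisms is a sphere \cite{Br}.

The maps $\Sigma_{n+1}\to\Sigma_n$ which forget the last coordinate are monotone, so all the $p_n$ are monotone. Since $L(P)\subset P$ and $P\cap\alpha=\emptyset$, the fiber of $p_n$ over each point of $P$ is a single point. Moreover,
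\[ \Sigma_{n+1}=\{(y,x)\in Y\times\Sigma_n:\ G(y)=p_n(x)\}. \]
Thus the shift $\Sigma_{n+1}\to\Sigma_n$ is the pullback of $G$ by $p_n$.

Suppose $\Sigma_n$ is a sphere. The shift is an ordinary covering away from the six points lying over the critical values of $G$. A small loop about one of these points is sent by $p_n$ to a loop winding once about the critical value. So the shift is a branched covering with the same local degrees as $G$. The space $\Sigma_{n+1}$ is connected, because it maps monotonically onto $Y$. By the Riemann--Hurwitz formula, it is a sphere.

By induction, $\Sigma_n$ is a sphere for every finite $n$, and therefore so is $\Sigma$. The same argument with $n=\infty$ shows that $F$ is a branched covering. It preserves orientation, since $c\circ\pi\circ F=G\circ\pi$. By \eqref{e:either}, $P(F)=p^{-1}(P)$, and this set is homeomorphic to $P$. The critical points of $F$ lie over critical points of $L$ or endpoints of $\alpha$, so they are not in $P(F)$. This proves part (2).

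Choose $\delta_0>0$ so that $G$ has degree at most two on each component of the preimage of a ball of radius $t\le\delta_0$. Such a component is covered by two balls of radius $t$, so its diameter is at most $4t$. Hence, for connected $E\subset\Sigma$,
\begin{equation}\label{e:contract}
\diam p(F(E))\le t<\delta_0\ \Longrightarrow\ \diam\pi(E)\le4t,\quad\diam p(E)\le4t/b .
\end{equation}
Iterating this, each fixed coordinate of an $n$th pullback of a small disc has diameter $O((4/b)^n)$. This gives (C1), with $J=\Sigma$.

Finally, take $r$ so small that no pullback $U_n(x,r)$ contains two critical points, or both a critical point and a postcritical point. Then each chain of pullbacks meets the critical set at most once, in a simple critical point. So all degrees are at most two.
\end{proof}

\subsection{The obstruction}
Choose a small Euclidean disc in $Q$ avoiding the corners, and a branch of $\tau$ on it. The preimage of this disc under $p$ is connected and open. So it contains a disc $\Delta$ on which $u=\tau\circ p$ is not constant. We show that $u$ is a foliated obstruction. Condition (O1) is vacuous.

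\smallskip\noindent{\bf No crossing.}
For $x\in\Sigma$, let $T(x)$ be the set of values of $\tau$ at the points of $\R^2$ lying over $p(x)$. It has the form $\pm t+\tau(\Z^2)$. If $p(x)\in\alpha$, then $T(x)$ is a fixed countable set $T_\alpha$, because $\alpha$ is weak. By \eqref{e:either}, for each $x\in\Delta$ and each $n$,
\[ u(x)\in\bigcup_{j<n}a^{-j}T_\alpha\qquad\text{or}\qquad a^nu(x)\in T(F^n(x)). \]
So the image of any map $\Phi$ as in (O3) lies in a countable union of lines. It therefore has empty interior, and (O3) follows.

\smallskip\noindent{\bf Finite energy.}
Fix $\delta>0$ with $2\delta<\delta_0$ and $a\delta<1/100$. For $w\le\delta$, say that a subset of $Q$ has \emph{width at most $w$} if it lies in the image of a rectangle with a weak side of length $\delta$ and another side of length $w$.

Let $E\subset\Sigma$ be a continuum, and suppose that $p(F(E))$ has width at most $w$, with rectangle $R$. We claim that $p(E)$ has width at most $2w/a$.

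By \eqref{e:contract}, $\diam p(E)\le8\delta/b$. Let $\tilde E$ be a component of the preimage of $p(E)$ in $\R^2$. It maps onto $p(E)$ and has diameter at most $32\delta/b<\delta$. The set $A\tilde E$ has diameter less than $1/100$, so it meets at most two of the images of $R$ under $\mathcal G$. By \eqref{e:either}, the interval $\tau(\tilde E)$ is covered by $T_\alpha$ and two intervals of length $w/a$. This proves the claim.

By induction, if $p(F^n(E))$ has width at most $\delta$, then $p(E)$ has width at most $\delta(2/a)^n$. If also $E\subset\Delta$, then $\osc_Eu\le2\delta(2/a)^n$.

Now let $(K,V)$ be a collar. Cover $K$ by $M$ small closed discs in $V$, whose images under $p$ have width at most $\delta$. Let $(K',V')$ be a lift of level $n$ and degree at most $D'$, with $V'\subset\Delta$. The connected set $K'$ is covered by at most $MD'$ components of the preimages of these discs, all lying in $V'$. So
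\[ \osc_{K'}u\le2MD'\delta\,(2/a)^n . \]
There are at most $(ab+1)^n$ lifts of level $n$, and $\sum_n(4(ab+1)/a^2)^n<\infty$ by \eqref{e:numbers}. This proves (O2).

Since $P(F)$ is infinite, $F$ is not conjugate to a Latt\`es map. By Theorem A(2), it is not conjugate to any rational map. This proves part (4).

\subsection{The multicurves}
Let $\gamma$ be a curve belonging to a multicurve. Consider the rectifiable loops $\beta$ in $Q-P$ which are freely homotopic there to $p\circ\gamma$. Let $l(\gamma)$ be the infimum of their lengths, and $h(\gamma)$ the infimum of their transverse variations $\int_\beta|d\tau|$. Both depend only on the isotopy class of $\gamma$.

The map $p$ has degree $\pm1$ and one-point fibers over $P$. So each such $\beta$ has odd winding number around a pair of points of $P$ exactly when $\gamma$ separates the corresponding points of $P(F)$. This has two consequences.

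First, $l(\gamma)>0$. Indeed, fix two points of $P(F)$ on each side of $\gamma$. A very short loop lies in a disc which misses the image of one point from each side, and it has winding number zero around that pair.

Second, if $\gamma$ separates the corners two from two, then $h(\gamma)>0$. Indeed, the abelianization of $\mathcal G$ is $(\Z/2)^4/\langle(1,1,1,1)\rangle$, with one generator for each corner. The class of $\beta$ there is the sum of two distinct generators. So $\beta$ determines in $\mathcal G$ a translation by $\pm m\neq0$, with $m$ depending only on $\gamma$. Then $h(\gamma)\ge|\tau(m)|>0$, since the weak slope is irrational.

Now suppose that a component of $F^{-1}(\gamma)$ has degree $k$ and is isotopic to $\gamma'$. A homotopy from $p\circ\gamma$ to $\beta$ lifts under $G$. The image of the lift under $c$ avoids $P$, because $c(y)\in P$ implies $G(y)\in P$. The map $c$ contracts lengths by at least the factor $b$. It divides transverse variation by $a$ outside $Z$, and annihilates it on $Z$. Hence
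\begin{equation}\label{e:lift}
l(\gamma')\le\frac kb\,l(\gamma),\qquad h(\gamma')\le\frac ka\,h(\gamma).
\end{equation}

It suffices to prove part (3) when the transition matrix $(m_{\gamma'\gamma})$ of $\Gamma$ is irreducible and $\lambda(\Gamma)>0$.

\smallskip\noindent{\bf Case 1: $h(\gamma)>0$ for some $\gamma\in\Gamma$.}
The degrees of the preimages of a curve add up to $ab+1$. So \eqref{e:lift} gives, for every $\gamma\in\Gamma$,
\[ \sum_{\gamma'\in\Gamma}m_{\gamma'\gamma}\,h(\gamma')^2\le\frac{ab+1}{a^2}\,h(\gamma)^2 . \]
Pairing with a positive Perron--Frobenius eigenvector gives $\lambda(\Gamma)\le(ab+1)/a^2<1/30$.

\smallskip\noindent{\bf Case 2: $h$ vanishes on $\Gamma$.}
Then each $\gamma\in\Gamma$ bounds a disc containing at most one corner. The monodromy of $F$ over this disc is generated by at most one involution, from the corner, and at most two transpositions, from $v_1$ and $v_2$. Its orbits have at most six elements, so $k\le6$ in \eqref{e:lift}. Thus $l(\gamma')<l(\gamma)$ whenever $m_{\gamma'\gamma}>0$. The matrix is therefore nilpotent, and this case does not occur.

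This completes the proof of Theorem B. \qed

\section{Complements}\label{s:comp}

\subsection{Arcs intersecting obstructions}
In \cite{PT}, obstructions are ruled out by showing that they cannot cross suitable invariant arcs. Foliated obstructions obey a similar principle. By (O1), the set $u(\Delta\cap\Omega)$ is countable. Hence \emph{$u$ is constant along every path in $\Delta$ which meets $J$ in a countable set.} Both corollaries follow from this.

\begin{proof}[Proof of Corollary \ref{c:access}]
By Theorem A there is a foliated obstruction $u$. Its value at any accessible point of $\Delta$ belongs to the countable set $u(\Delta\cap\Omega)$. Choose a closed disc in $\Delta$ on which $u$ is not constant. For every $t$ strictly between the extreme values of $u$ on this disc, the level set $u^{-1}(t)$ separates the disc. So it contains a nondegenerate continuum. These continua are disjoint. All but countably many of them lie in $J$ and contain no accessible point.
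\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mating}]
Let $q:K(p_1)\to S^2$ be the natural map. Its image contains $J$. Suppose that $u$ is a foliated obstruction. By the hypothesis on $p_1$ and the principle above, $u\circ q$ is locally constant on $q^{-1}(\Delta)$. So $u$ takes only countably many values on $\Delta\cap J$, and hence on $\Delta$. This is impossible for a nonconstant continuous function on a disc. Theorem A now applies.
\end{proof}

\subsection{Maps with a Fatou set}
If $\Omega\neq\emptyset$, condition (O3) may be dropped. That is, \emph{$F$ is then conjugate to a rational map if and only if every continuous function on a disc satisfying {\rm(O1)} and {\rm(O2)} is constant.}

One direction follows from Theorem A(1). For the other, note that in \S3.4 the conclusion $J(f)=\rs$ was reached without using (O3). This conclusion is impossible here, since $\Omega_0$ lies in the Fatou set of $f$ by Montel's theorem.

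\subsection{What remains open}
A foliated obstruction is not a finite object, and we have not classified these obstructions. Theorem B shows that any classification must include foliations without closed leaves. We do not know whether all of those come from pillowcases, as they do in \S\ref{s:B}. Nor do we know whether Theorem A has an analogue without hypothesis (C2).

\end{document}
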